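\documentclass[reqno,a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\sph}{\mathbb S^2}
\newcommand{\Lb}{\underline L}
\newcommand{\db}{\underline d}
\newcommand{\Qb}{\underline Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\fB}{\mathfrak B}
\newcommand{\Os}{O_{\rm s}}
\newcommand{\Ob}{O_{\rm b}}
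\newcommand{\jl}{\langle\ell\rangle}
\newcommand{\up}{\mathrm{up}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Evaporation of Schwarzschild black holes]{The evaporation of Schwarzschild black holes in semiclassical gravity, down to the Planck scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the evaporation law of a Schwarzschild black hole from the four-dimensional semiclassical Einstein equation, with zero cosmological constant and a quantized massless scalar field. We construct a spacetime and a Hadamard state which solve this equation to all orders in $\hbar/M^2$ while the mass $M$ falls from infinity to a fixed multiple of the Planck mass. The mass obeys $dM/dt=-c\hbar M^{-2}(1+o(1))$, where $c$ is Hawking's constant. The spacetime extends from inside the horizon out to distances comparable to the remaining lifetime. Among slowly varying spherically symmetric solutions without incoming radiation, it is unique to all orders.
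\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The prediction that black holes evaporate \cite{Haw} has two parts. The first is that a quantum field on a black hole of mass $M$ carries a steady thermal flux to infinity. In Planck units, and for a massless scalar field, its luminosity is $c/M^2$, where
\begin{equation}\label{eq:c}
c=\frac1{2\pi}\sum_{\ell\ge0}(2\ell+1)\int_0^\infty\frac{\omega\,\Gamma_\ell(\omega)}{e^{8\pi\omega}-1}\,d\omega>0 .
\end{equation}
Here $\Gamma_\ell$ is the transmission probability of the Schwarzschild spacetime of mass one. The second part is that the geometry responds through the semiclassical Einstein equation
\begin{equation}\label{eq:SCE}
G_{ab}=8\pi\langle T_{ab}\rangle
\end{equation}
by passing slowly through the Schwarzschild family, with $\dot M=-c/M^2$. The black hole should then reach the Planck scale after a time $M^3/3c$.

The first part is well understood. The thermal flux has been derived in several models of collapse \cite{FH,Bac,Haf}. The state expected at late times is the Unruh state \cite{Unr}; see \cite{GMS} for a recent discussion of its universality. It was constructed and shown to be Hadamard on Schwarzschild in \cite{DMP}, for massless fermions on slowly rotating Kerr in \cite{GHW}, and for bosonic Teukolsky fields on all subextreme Kerr spacetimes by H\"afner and Klein \cite{HK}, who name evaporation among their motivations. In all of these works the metric is prescribed.

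Much less is known about the second part; see the review \cite{dR}. The usual treatment inserts the stationary flux into an energy balance \cite{Page}. Its consistency was argued in \cite{HI,Bar,Mas}, and a quasi-stationary backreacted geometry in closed form is proposed in \cite{dRM}. Other approaches use the anomaly-induced effective action \cite{LT}, or deduce a loss of mass for a given solution of \eqref{eq:SCE} from an averaged energy condition \cite{MPRZ}. To our knowledge, none of these works controls the renormalized stress-energy tensor of a Hadamard state, on the self-consistent metric, over a time in which the mass changes appreciably.

In this work we obtain such control for the whole semiclassical life of the black hole. We must first say what a solution is. Equation \eqref{eq:SCE} contains fourth derivatives of the metric and admits runaway solutions at Planck frequencies, so its physical content is usually taken to lie in its expansion in $\hbar$ \cite{Sim,FW}; see \cite{GMMPS} for the linearization at Minkowski space. For a massless field on Schwarzschild the only expansion parameter is $\hbar/M^2$. We therefore ask that \eqref{eq:SCE} hold up to an error which decays faster than any power of $M$. The state is not approximated. It is an exact positive Hadamard state on the spacetime we construct.

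The main difficulty is the far zone. Waves on Schwarzschild decay only polynomially, and during its lifetime the black hole is in causal contact with distances $r\sim M^3$. At those distances the metric varies on the scale $r$, while the radiation has wavelength $M\ll r$. The radiation there also carries as much energy as the black hole itself. We handle this by subtracting a Hadamard parametrix which is cut off at the scale $r$. The remainder has the form $(E^+\otimes E^+)S$, where $E^+$ is the retarded Green operator and $S$ is a smooth kernel that depends locally on the metric. A single classical estimate in $L^2$ then controls the stress-energy tensor, and no pointwise decay is needed. Only forward evolution of smooth functions occurs, so the blueshift at the horizon plays no role.

A second difficulty is that $\langle T_{ab}\rangle$ depends on the entire past of the metric, with a loss of derivatives. We show that it varies as slowly as the metric does, and that its memory fades at a small polynomial rate. If the mass itself is used as the time coordinate, these two facts turn \eqref{eq:SCE} into a fixed point problem in which each iteration gains a power of $M$.

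Our result is the following.

\begin{theorem}\label{thm:main}
Let $A\ge1/c$. There are $\delta>0$, a spherically symmetric globally hyperbolic spacetime
\[
\cM=\{t<t_0,\ M(t)<r<AM(t)^3\}\times\sph
\]
with metric $g$ of the form \eqref{eq:g}, and a Hadamard state of the massless scalar field on it, with the following properties. The mass $M(t)$ decreases from $\infty$ to a fixed number $M_0$, and as $M\to\infty$:
\begin{enumerate}
\item $G_{ab}-8\pi\langle T_{ab}\rangle=O(M^{-\infty})$, uniformly on $\cM$ and with all derivatives.
\item The mass obeys
\[
\frac{dM}{dt}=-\frac{c}{M^2}\bigl(1+O(M^{-\delta})\bigr).
\]
In particular, it falls from $M$ to $M_0$ in the time $\frac{M^3}{3c}(1+O(M^{-\delta}))$.
\item The metric differs by $O(M^{-1}\log M)$ from the Schwarzschild metric with $M(t)$ inserted as its mass. The apparent horizon is timelike and has radius $2M(1+o(1))$. The energy flux $-4\pi r^2\langle T^r{}_t\rangle$ through every sphere is $cM^{-2}(1+O(M^{-\delta}))$.
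\end{enumerate}
Conversely, consider any admissible metric (Definition~\ref{def:adm}) whose Unruh state (Definition~\ref{def:Unruh}) solves \eqref{eq:SCE} on the region \eqref{eq:D}, exactly or up to $O(|t|^{-\infty})$. Then its mass obeys \textup{(2)}. With the mass as time coordinate, it agrees with $g$ on $\cM$ up to $O(M^{-\infty})$.
\end{theorem}

The time $t$ is advanced time near the horizon and retarded time for $r\ge4M$. Both radial boundaries of $\cM$ are spacelike, and $\cM$ contains the full causal past of each of its points. No boundary condition is imposed at finite distance. With $\hbar$ restored, the relative error in (1) is at most $C_n(\hbar/M^2)^n$ for every $n$, as long as $M\ge M_0\sqrt\hbar$.

\subsection{Outlook}
We do not prove that an exact solution of \eqref{eq:SCE} exists. Theorem~\ref{thm:main} determines to all orders any exact solution in the admissible class. We also do not continue the solution to future null infinity. The omitted region cannot influence the black hole, but it would be needed to define the Bondi mass. Nothing is claimed below the mass $M_0$.

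The natural next case is Kerr, where the Unruh state is available from \cite{HK}. It would require inverting the linearized Einstein operator without spherical symmetry, as in the formal solutions of \cite{Hin}.

\subsection{Structure of the paper}
Section~\ref{sec:geo} introduces the class of metrics and reduces the Einstein equation to three scalar equations. Section~\ref{sec:cl} proves the classical estimate. In Section~\ref{sec:U} we construct the Unruh state on every admissible metric and estimate its stress-energy tensor. Section~\ref{sec:flux} identifies the leading flux with \eqref{eq:c}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:SCE}.

\subsection{Preliminaries, notations, and conventions}
We use Planck units and the signature $(-+++)$. The field equation is $P\phi=0$ with $P=-\Box_g$. A two-point function is a distributional bisolution $W$ of positive type with $W(x,x')-W(x',x)=iE(x,x')$, where $E$ is the advanced minus the retarded Green function. It defines a quasi-free state. It is Hadamard if, at every point $(x,\xi;x',\xi')$ of its wavefront set, $g^{-1}\xi$ is null and future directed and $g^{-1}\xi'$ is null and past directed. We use the following standard facts.

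\smallskip\noindent
(H1) A Hadamard two-point function is singular only at null related points. Near the diagonal it differs by a $C^j$ function from
\[
H_j^+=\frac1{8\pi^2}\Bigl(\frac U{\sigma_+}+\sum_{i\le j}V_i\,\sigma^i\log\sigma_+\Bigr)
\]
for every $j$, where $\sigma$ is half the squared geodesic distance. Two Hadamard two-point functions differ by a smooth function, and the Hadamard property propagates from a Cauchy surface \cite{FSW,KW,Rad}.

\smallskip\noindent
(H2) The coefficients $U,V_i$ are obtained by integrating transport equations along geodesics, and they are symmetric \cite{Mor1}. Applying $P$ to $H^+_j$ in either variable gives a smooth function plus a smooth multiple of $\sigma^j\log\sigma_+$. The difference $E/2-\Im H_j^+$ is $C^j$ and is determined by the metric locally \cite{BGP}.

\smallskip\noindent
(H3) For $j\ge3$, the renormalized stress-energy tensor is
\[
T_{ab}:=\langle T_{ab}\rangle=T^{\rm cl}_{ab}\bigl[\Re W-\Re H_j^+\bigr]+C_{ab}.
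\]
Here $T^{\rm cl}$ applies the bilinear form $\partial_a\phi\,\partial_b\phi-\frac12g_{ab}|\nabla\phi|^2$ to a symmetric kernel and restricts to the diagonal, and $C_{ab}$ is a local curvature expression. The tensor $T$ is conserved and covariant \cite{Wald,Mor2}. The renormalization constants in $C_{ab}$ are arbitrary but fixed.

\smallskip
The rotation generators on $\sph$ are denoted by $\Omega$, and $\jl=1+\ell$. We write $u=\Os(h)$ if $u$ and all its derivatives along $t\partial_t$ and $r\partial_r$ are $O(h)$; such a function varies \emph{slowly}. We write $u=\Ob(h)$ for the same statement with $r\partial_t$, $r\partial_r$, $\Omega$, in each variable if $u$ is a kernel. Where $r\lesssim|t|$, the first bound implies the second. Tensors are measured in the frame $\partial_t,\partial_r,r^{-1}\Omega$.

\section{The spacetime}\label{sec:geo}

\subsection{Admissible metrics}
Fix a smooth function $\nu(y)$ with $|\nu|\le1$, equal to $-1$ for $y\le3$ and to $1$ for $y\ge4$. Let $M(t)$, $\mu(t,y)$, $n(t,y)$ be given for large negative $t$ and for $y\ge1/2$. We set $y=r/M(t)$ and
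\[
m=M(1+\mu),\qquad f=1-\frac{2m}r,\qquad \log N=\int_4^y n(t,y')\frac{dy'}{y'^2},\qquad \beta=\frac{1+\nu}f,
\]
with $\beta=0$ for $y\le3$. The metric is
\begin{equation}\label{eq:g}
g=\gamma+r^2g_{\sph},\qquad \gamma=-N^2f\,dt^2-2N\nu\,dt\,dr+(1-\nu)\beta\,dr^2 .
\end{equation}
It has the ingoing Eddington--Finkelstein form for $y\le3$ and the outgoing one for $y\ge4$. The function $m$ is the Misner--Sharp mass. For constant $M$ and $\mu=n=0$, this is the Schwarzschild metric.

\begin{definition}\label{def:adm}
The metric \eqref{eq:g} is \emph{admissible} if $M$ is nonincreasing, $\mu(t,4)=0$, and for some $\delta_0\in(0,1/3]$
\[
1\le M\lesssim|t|^{1/3},\qquad \partial_t\log M=\Os(|t|^{-1}),\qquad \mu,\,n=\Os(\eta),\quad \eta:=|t|^{-\delta_0}.
\]
\end{definition}

No evaporation law is assumed here; constant mass is allowed. All constants below depend only on the bounds in this definition. We put $C_0=6cA\ge6$ and work on
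\begin{equation}\label{eq:D}
\cD=\{t\le t_0,\ M(t)\le r\le C_0|t|\}\times\sph ,
\end{equation}
where $t_0$ is sufficiently negative.

\subsection{The null frame}
The vector fields
\[
L=(1-\nu)N^{-1}\partial_t+f\partial_r,\qquad \Lb=\beta N^{-1}\partial_t-\partial_r
\]
are null and future directed, and $\gamma^{-1}(d\psi,d\psi)=-L\psi\,\Lb\psi$. The volume density of $\gamma$ is $N$. A direct computation gives
\begin{equation}\label{eq:box}
-\Box_\gamma=(\Lb+\db)L=(L+d)\Lb ,
\end{equation}
where
\begin{equation}\label{eq:d}
\begin{aligned}
d&:=\dv L=N^{-1}\bigl(\partial_r(Nf)-\partial_t\nu\bigr)=2Mr^{-2}\bigl(1+\Os(\eta)\bigr),\\
\db&:=\dv\Lb=N^{-1}(\partial_t\beta-\partial_rN)=\Os(\eta/r).
\end{aligned}
\end{equation}
In particular $\Box_\gamma r=d$.

Both $L$ and $\Lb$ point out of $\cD$ at its two radial boundaries, so $\cD$ is a past set. The function
\[
\tau=t+\frac{M}{2C_0}\int_4^y\nu(y')\,dy'
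\]
satisfies $\tau\asymp t$ and $L\tau\asymp\Lb\tau\asymp1$ on $\cD$. The slices $\Sigma_s=\{\tau=s\}\cap\cD$ are therefore compact and uniformly spacelike. For $s\ll t_0$, Cauchy data on $\Sigma_s$ determine a solution on $\cD\cap\{\tau\ge s\}$. The interior of $\cD$ is globally hyperbolic.

\subsection{The Einstein tensor}
For a symmetric tensor $S$ we set
\[
B[S]=\frac r4\Bigl((1-\nu)S(\Lb,\Lb)+\frac{1+\nu}{f^2}S(L,L)\Bigr).
\]
For $y\ge4$ this equals $rS_{rr}/2$.

\begin{lemma}\label{lem:Ein}
We have
\begin{equation}\label{eq:Ein}
\partial_tm=\frac{r^2}2G^r{}_t,\qquad \partial_rm=-\frac{r^2}2G^t{}_t,\qquad \partial_r\log N=B[G]+\Upsilon ,
\end{equation}
where
\[
\Upsilon=\frac1{2N}\Bigl((1-\nu)\partial_t\beta+\frac{1+\nu}{f^2}\bigl((1-\nu)\partial_tf+f\partial_t\nu\bigr)\Bigr)
\]
is supported in $3\le y\le4$ and is $\Os(|t|^{-1})$.
\end{lemma}

\begin{proof}
The $(t,r)$ block of the Einstein tensor of a warped product is
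\[
G_{ab}=-\frac2r\nabla_a\nabla_br+\gamma_{ab}\Bigl(\frac2r\Box_\gamma r+\frac{f-1}{r^2}\Bigr).
\]
Since $f=|\nabla r|^2$, it follows that $\nabla_am=\frac{r^2}2(G_a{}^b-\delta_a^b\operatorname{tr}_\gamma G)\nabla_br$. These are the first two identities. From $\nabla_LL=d\,L$ and $\nabla_{\Lb}\Lb=\db\,\Lb$ we get $G(\Lb,\Lb)=-2\db/r$ and $G(L,L)=-2(Lf-df)/r$. By \eqref{eq:d} these read
\[
\partial_r\log N=\frac r2G(\Lb,\Lb)+\frac{\partial_t\beta}N,\qquad
f^2\partial_r\log N=\frac r2G(L,L)+\frac{(1-\nu)\partial_tf+f\partial_t\nu}N .
\]
The third identity is a convex combination of these two.
\end{proof}

\begin{lemma}\label{lem:Bianchi}
Let $\cE$ be a conserved, spherically symmetric, symmetric tensor with $\cE=\Os(|t|^C)$ for some $C$. If $\cE^t{}_t$, $B[\cE]$ and $\cE^r{}_t|_{y=4}$ are $O(|t|^{-\infty})$, then $\cE=\Os(|t|^{-\infty})$.
\end{lemma}

\begin{proof}
By interpolation, a polynomial $\Os$ bound and an $O(|t|^{-\infty})$ bound together give $\Os(|t|^{-\infty})$. The three quantities $\cE^t{}_t$, $\cE^r{}_t$, $B[\cE]$ determine the $(t,r)$ block of $\cE$ with bounded coefficients. Indeed, if the first two vanish, the block is a multiple of $dr\otimes dr$, and $B[dr\otimes dr]=r/2$. The $t$ component of the conservation law is
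\[
\partial_r(Nr^2\cE^r{}_t)+\partial_t(Nr^2\cE^t{}_t)=\tfrac12Nr^2\cE^{ab}\partial_tg_{ab}.
\]
Thus $z=Nr^2\cE^r{}_t$ satisfies $\partial_rz=O(|t|^{-1})z+O(|t|^{-\infty})$. As $r\lesssim|t|$, Gr\"onwall's inequality gives $z=O(|t|^{-\infty})$. The $r$ component of the conservation law expresses the angular part of $\cE$ through the $(t,r)$ block and its first derivatives.
\end{proof}

\section{Classical field estimates}\label{sec:cl}

We work with $\psi=r\phi$ and the operator
\[
\cP=NrPr^{-1}=N(-\Box_\gamma+V),\qquad V=-r^{-2}\Delta_{\sph}+d/r .
\]
For $y\ge4$ it takes the form
\begin{equation}\label{eq:Pfar}
\cP=2\partial_t\partial_r-\partial_rNf\partial_r+NV .
\end{equation}
Given $t_1\le t_0$ and $\varrho\le C_0|t_1|$, we define a cone and a weight,
\[
\cC=\{t\le t_1,\ M(t)\le r\le\varrho+t_1-t\}\times\sph,\qquad \varpi=\Bigl(1+\frac{|t-t_1|}\varrho\Bigr)^{-1}.
\]
The cone is a past set contained in $\cD$. With $D^\alpha$ running over words in $r\partial_r$, $M\partial_t$, $\Omega$, we set
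\[
\|\psi\|_{k,\vartheta}^2=\sum_{|\alpha|\le k}\int_\cC\varpi^\vartheta r^{-5/2}|D^\alpha\psi|^2\,dt\,dr\,d^2\omega .
\]
These norms allow outgoing waves of wavelength $M$ at all radii.

\begin{proposition}\label{prop:cl}
There are universal constants $\theta\in(0,1/2]$ and $Y_0$ with the following property. For every $k$ there are $k'$ and $C$ such that, for every cone with $\varrho\ge Y_0M(t_1)$, for $\vartheta\in\{0,\theta\}$, and for every smooth $\psi$ vanishing for $t\ll t_1$,
\[
\|\psi\|_{k,\vartheta}\le C\|r^2\cP\psi\|_{k',\vartheta}.
\]
\end{proposition}

The proof combines the redshift and $r^p$ multipliers of Dafermos and Rodnianski \cite{DR1,DR2} with a Morawetz multiplier as in \cite{BS,DR1}. Since derivatives may be lost, it suffices to treat one spherical harmonic of degree $\ell$, with constants that grow polynomially in $\ell$. So let $\psi=\psi(t,r)$ be real, and put
\[
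V=\frac{\ell(\ell+1)}{r^2}+\frac dr>0,\qquad F=(-\Box_\gamma+V)\psi,
\]
\[
\fB=r^{-1/2}\bigl((L\psi)^2+V\psi^2\bigr)+Mr^{-3/2}(\Lb\psi)^2 .
\]
For $y\ge4$ we have $L=f\partial_r$. Hardy's inequality therefore gives, on each slice $t=\text{const}$ of $\cC$,
\begin{equation}\label{eq:Hardy}
\int r^{-5/2}\psi^2\,dr\lesssim\int\fB\,dr .
\end{equation}

\subsection{Currents}
A \emph{current} is a vector field $J=QL+\Qb\Lb$, where $Q$ is a quadratic form in $(\Lb\psi,\psi)$ and $\Qb$ is a quadratic form in $(L\psi,\psi)$. By \eqref{eq:box}, $\dv J$ is a quadratic form in $(L\psi,\Lb\psi,\psi)$ plus terms linear in $F$. We call $J$ \emph{positive} if $Q,\Qb\ge0$. A positive current has nonnegative flux through every future boundary, so that $\int\dv J\ge0$ over $\cC$ or any smaller past set. The basic example is
\[
J[a,b]=\bigl(b(\Lb\psi)^2+aV\psi^2\bigr)L+\bigl(a(L\psi)^2+bV\psi^2\bigr)\Lb ,
\]
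for which
\begin{equation}\label{eq:div}
\begin{aligned}
\dv J[a,b]={}&(\Lb a-\db a)(L\psi)^2+(Lb-db)(\Lb\psi)^2\\
&+\dv(aVL+bV\Lb)\,\psi^2+2(aL\psi+b\Lb\psi)F .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:J1}
There are a positive current $J_1$, a compact interval $Z\subset(2,\infty)$ and constants $c_1,C_1>0$, with $Z,c_1,C_1$ independent of $\ell$, such that
\[
\dv J_1\le-c_1\fB+C_1\mathbf 1_Z(y)\fB+Cr^{3/2}F^2,\qquad J_1(dt)\lesssim r\fB .
\]
\end{lemma}

\begin{proof}
Take $J_1=J[r^{1/2},M^{1/2}b_0(y)]$, with $b_0>0$ equal to $e^{\lambda y}$ for $y\le3$ and to $y^{-1/2}$ for $y\ge4$. By \eqref{eq:d}, the coefficient of $(L\psi)^2$ in \eqref{eq:div} is $-\frac12r^{-1/2}(1+O(\eta))$.

For large $y$, the coefficient of $(\Lb\psi)^2$ is at most $-\frac14Mr^{-3/2}$. In the coefficient of $\psi^2$, the term $f\partial_r(r^{1/2}V)\le-r^{-1/2}V$ dominates, as all other terms are smaller by a factor $O(1/y)$.

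For $1\le y\le3$, the coefficient of $\psi^2$ is $-(\lambda+O(1))bV/M$, which is negative for large $\lambda$. The coefficient of $(\Lb\psi)^2$ is $b(\lambda f/M-d)$, up to an error $O(\eta b/M)$. It is negative for $y\le2+\epsilon$ if $\epsilon$ is small. The terms containing $F$ are handled by the Cauchy--Schwarz inequality.
\end{proof}

On $\cC$ we have $r\,\partial_t\log\varpi\le1$. For small $\theta$ we can therefore integrate $\dv(\varpi^\vartheta J_1)$ and obtain
\begin{equation}\label{eq:J1}\int_\cC\varpi^\vartheta\fB\lesssim\int_\cC\varpi^\vartheta\bigl(\mathbf 1_Z\fB+r^{3/2}F^2\bigr).
\end{equation}
It remains to control the compact region $y\in Z$.

\begin{lemma}\label{lem:J2}
Let $g$ be the Schwarzschild metric with $M=1$, and let $F=0$. There is $Y_0$ such that for each $\ell$ there is a current $J_2$, with smooth coefficients depending only on $r\ge1$, which satisfies the following with constants independent of $\ell$.
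\begin{enumerate}
\item For $r\ge2$, the current $J_2$ is positive and $\dv J_2\le0$.
\item On each slice $t=\mathrm{const}$,
\[
\int_Z\fB\,dr\le\frac{c_1}{2C_1}\int_2^{Y_0}\fB\,dr+C\jl^2\int_2^{Y_0}(-\dv J_2)\,dr .
\]
\item For large $r$, $J_2=J[a,fb]$ with bounded constants $a,b$, up to terms with exponentially decaying coefficients. On bounded $r$-intervals, $Q$ and $\Qb$ and their coefficient derivatives are $O(\fB)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use static coordinates $(t_s,x)$, where $dx=dr/f$, and write a prime for $\partial_x$. The equation is $\psi_{tt}-\psi_{xx}+\cW\psi=0$ with $\cW=fV$. Moreover $L=\partial_t+\partial_x$ and $f\Lb=\partial_t-\partial_x$. To a pair $(j^0,j^1)$ we associate the current with $Q=(j^0+j^1)/2f$ and $\Qb=(j^0-j^1)/2$. Its divergence is $-K/f$, where $K=-\partial_tj^0-\partial_xj^1$.

In both cases below, the current is smooth across $r=2$ and satisfies
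\[
|Q|\lesssim f(\Lb\psi)^2+V\psi^2,\qquad |\Qb|\lesssim(L\psi)^2+fV\psi^2\qquad(r\ge2).
\]
We make it positive by adding a large multiple of the conserved current $J[1,f]$.

\emph{Large $\ell$.} Let
\[
j^0=\psi_t(z\psi_x+h\psi),\qquad j^1=-\tfrac12z(\psi_t^2+\psi_x^2-\cW\psi^2)-h\psi\psi_x+\tfrac12h'\psi^2,
\]
with $h=z'/2-h_0$. Then
\[
K=h_0\psi_t^2+(z'-h_0)\psi_x^2+\bigl(-\tfrac12z\cW'-\tfrac14z'''-h_0\cW+\tfrac12h_0''\bigr)\psi^2,
\]
\[
-\tfrac12\cW'=f\Bigl(\ell(\ell+1)\frac{r-3}{r^4}+\frac{3r-8}{r^5}\Bigr).
\]
Let $z$ be a nondecreasing function of $r$ which is constant for large $r$ and equals $\arctan(\lambda(r-3))$ on $[2,\sup Z+4]$. For large $\lambda$ we have $z'''<0$ at $r=3$, and $z'''=O(f)$ everywhere. Hence, for $\ell\ge\ell_0$, the function $-\frac12z\cW'-\frac14z'''$ is nonnegative for $r\ge2$ and is $\gtrsim f$ on $[2,\sup Z+4]$. Take $h_0=\epsilon\ell^{-2}f\chi(r)$, with $\epsilon$ small and $\chi$ a cutoff equal to $1$ for $r\le\sup Z$ and to $0$ for $r\ge\sup Z+1$. Then $K\ge0$ for $r\geq 2$, and $K\gtrsim\ell^{-2}\fB$ on $Z$.

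\emph{Bounded $\ell$.} The function $u=rP_\ell(r-1)$, with $P_\ell$ the Legendre polynomial, solves $u''=\cW u$ and satisfies $u\ge r$ for $r\ge2$. Put $q=u'/u=O(f)$ and $\Psi=\psi_x-q\psi$. The equation becomes $\psi_{tt}=(\partial_x+q)\Psi$. Let
\[
j^0=z\psi_t\Psi,\qquad j^1=-\tfrac12z(\Psi^2+\psi_t^2),\qquad z=-e^{-\lambda r}.
\]
For large $\lambda$,
\[
K=(\tfrac12z'-qz)\Psi^2+(\tfrac12z'+qz)\psi_t^2\ge\tfrac14z'(\Psi^2+\psi_t^2).
\]
To recover $\psi$ itself, note that $\partial_r(\psi/u)=O(|\Psi|+|\psi_t|)$ along a slice, on compact subsets of $r>2$. We may assume $3\in Z$. Let $a_0$ be the value of $\psi/u$ at $r=3$. Then
\[
\int_Z\fB\,dr\lesssim a_0^2+\int_ZK\,dr,\qquad
a_0^2\int_3^{Y_0}r^{-5/2}u^2dr\le C\int_2^{Y_0}\fB\,dr+C_{Y_0}\int_2^{Y_0}K\,dr .
\]
The second bound uses \eqref{eq:Hardy}, and its constant $C$ is independent of $Y_0$. Since $\int^\infty r^{-5/2}u^2dr=\infty$, property (2) holds for large $Y_0$.
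\end{proof}

\subsection{Integrated estimates}
The Morawetz current tolerates the deviation from Schwarzschild only when $\eta\ll\jl^{-2}$. We therefore split time at $t_\ell=-K_0\jl^{\,d_0}$, where $d_0=2/\delta_0$ and $K_0$ is a large constant.

\begin{lemma}\label{lem:early}
If $t_1\le t_\ell$, then $\int_\cC\varpi^\vartheta\fB\lesssim\jl^C\int_\cC\varpi^\vartheta r^{3/2}F^2$.
\end{lemma}

\begin{proof}
We transplant $J_2$ to $g$ by scaling. That is, in $Q$ and $\Qb$ we replace $r$, $L\psi$, $\Lb\psi$ by $y$, $ML\psi$, $M\Lb\psi$, and we multiply the result by $M^{-3/2}$. Its divergence differs from the Schwarzschild expression by
\[
O(\eta\fB)+O\bigl(r^{3/4}|F|\fB^{1/2}\bigr).
\]
For bounded $y$ this is clear. For large $y$ it follows from Lemma~\ref{lem:J2}(3), \eqref{eq:div} and \eqref{eq:d}, as follows. The errors in the coefficients of $(L\psi)^2$ and $V\psi^2$ are $O(M^{1/2}(\eta/r+|t|^{-1}))$. The error for $(\Lb\psi)^2$ is $O(\eta M^{3/2}r^{-2})$. The potential differs from the Schwarzschild one by $O(\eta Mr^{-3})$. All resulting terms are $O(\eta\fB)$, because $(Mr)^{1/2}/|t|\lesssim|t|^{-1/3}\le\eta$.

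Let $J=J_2+\kappa J_1$ with $\kappa=\epsilon_1\jl^{-2}$. Consider the region $y\ge2-\epsilon_2\jl^{-2}$, where $\epsilon_2\ll\epsilon_1\ll1$. For large $K_0$ we have $\eta\ll\epsilon_2\jl^{-2}$. The inner boundary of this region is then spacelike, and $J$ is positive on the region. Every slice of $\cC$ contains the interval $2\le y\le Y_0$, since $\varrho\ge Y_0M(t_1)$ and $\dot M$ is small. By Lemmas~\ref{lem:J1} and~\ref{lem:J2}, on each slice,
\[
\int\dv J\,dr\le-\frac{c_1\kappa}4\int\fB\,dr+C\jl^2\int r^{3/2}F^2dr .
\]

Now multiply $J$ by $\varpi_\ell^\vartheta$, where $\varpi_\ell$ is $\varpi$ with $\varrho$ replaced by $K_0\jl^4\varrho$. The two weights are comparable up to a polynomial in $\ell$. The rate $p=\partial_t\log\varpi_\ell$ satisfies
\[
rp\le1,\qquad Mp\lesssim K_0^{-1}\jl^{-4}+|t_1|^{-2/3}.
\]
The new term $\vartheta p\,\kappa J_1(dt)$ is $O(\theta\kappa\fB)$. Since $J_2(dt)\lesssim(Mr)^{1/2}\fB$, the new term $\vartheta p\,J_2(dt)$ is $O((Mp)^{1/2}\fB)$. Both are absorbed when $\theta$ is small and $K_0$ is large. Integration bounds $\int\varpi^\vartheta\mathbf 1_Z\fB$, and \eqref{eq:J1} completes the proof.
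\end{proof}

\begin{lemma}\label{lem:late}
If $\psi$ vanishes for $t\le-T$, then $\int_\cC\fB\lesssim T^C\int_\cC F^2$, with constants independent of $\ell$.
\end{lemma}

\begin{proof}
The current $J_3=J[N,Nf]$ is the energy current of $2\partial_t$. In \eqref{eq:div}, its coefficients of $(L\psi)^2$, $(\Lb\psi)^2$ and $\psi^2$ are, respectively,
\[
\beta\,\partial_t\log N-\partial_t\beta,\qquad (1-\nu)N^{-1}\partial_t(Nf)+f\partial_t\nu,\qquad 2N^{-1}\partial_t(NV).
\]
Hence $\dv J_3=O(|t|^{-1})\,\mathfrak e+4F\partial_t\psi$, where $\mathfrak e=(L\psi)^2+(\Lb\psi)^2+V\psi^2$.

Consider $J=M^{1/2}J_3+K_2M|t|^{-1}J_1$ on the region $Nf\ge-K_1M/|t|$. For large $K_1$, the inner boundary of this region is spacelike. For $K_2\gg K_1$, the current $J$ is positive there. For $y<\inf Z$, the errors from $M^{1/2}J_3$ are $O(M|t|^{-1}\fB)$, and they are absorbed by the term $-c_1K_2M|t|^{-1}\fB$. For $y\ge\inf Z$ we have $J(d\tau)\gtrsim M^{1/2}\mathfrak e$, so all errors are $O(|\tau|^{-1}J(d\tau))$. Thus
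\[
\dv J\le C_2|\tau|^{-1}J(d\tau)+T^C\bigl(|F|\fB^{1/2}+F^2\bigr).
\]
We also have $J(d\tau)\gtrsim T^{-C}\fB$. Integrating $\dv(|\tau|^{C_2+1}J)$ bounds $\int\mathbf 1_Z\fB$, and \eqref{eq:J1} gives the claim.
\end{proof}

If $t_1>t_\ell$, we apply Lemma~\ref{lem:early} to the cone $\cC\cap\{t\le t_\ell\}$. We then apply Lemma~\ref{lem:late} to $\zeta(t)\psi$, where $\zeta=0$ for $t\le2t_\ell$ and $\zeta=1$ for $t\ge t_\ell$. The commutator with $\zeta$ is controlled by the first step. For $t\ge2t_\ell$, all weights are bounded above and below by powers of $\jl$. Together with \eqref{eq:Hardy}, this proves for every cone that
\begin{equation}\label{eq:base}
\|\psi\|_{0,\vartheta}\lesssim\jl^C\|r^2F\|_{0,\vartheta}.
\end{equation}

\subsection{Higher derivatives}

\begin{proof}[Proof of Proposition~\ref{prop:cl}]
Let $\|\cdot\|_j$ denote the norm $\|\cdot\|_{j,\vartheta}$ without angular derivatives. It can equivalently be defined using the fields $rL$ and $M\Lb$. Put $F_1=F-V\psi$, so that $\|r^2F_1\|_j\lesssim\|r^2F\|_j+\jl^2\|\psi\|_j$. By \eqref{eq:base}, it suffices to show
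\begin{equation}\label{eq:gain}
\|\psi\|_j\lesssim\|\psi\|_{j-1}+\|r^2F_1\|_{j-1},\qquad j\ge1 .
\end{equation}
The equation gives $(M\Lb)(rL)\psi=(M/r)\bigl(r^2F_1+\Os(1)\,rL\psi\bigr)$, which takes care of mixed derivatives. For $u_j=L^j\psi$ and $\underline u_j=\Lb^j\psi$, induction with \eqref{eq:box} gives
\[
(\Lb+j\db)u_j=F_j,\qquad (L+jd)\underline u_j=\underline F_j ,
\]
where $\underline F_1=F_1$ and
\[
F_{j+1}=(L+d)F_j-j\bigl((L+d)\db\bigr)u_j,\qquad
\underline F_{j+1}=(\Lb+\db)\underline F_j-j\bigl((\Lb+\db)d\bigr)\underline u_j .
\]
Consequently $\|r^{j+1}F_j\|_0$ and $\|rM^j\underline F_j\|_0$ are bounded by the right-hand side of \eqref{eq:gain}. Next,
\begin{align*}
\dv(au_j^2\Lb)&=\bigl(\Lb a-(2j-1)\db a\bigr)u_j^2+2au_jF_j,& a&=\varpi^\vartheta r^{2j-3/2},\\
\dv(b\underline u_j^2L)&=\bigl(Lb-(2j-1)db\bigr)\underline u_j^2+2b\underline u_j\underline F_j,& b&=\varpi^\vartheta M^{2j}r^{-3/2}.
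\end{align*}
For small $\theta$, the first bracket is at most $-a/4r$. The second is at most $-b/4r$, because $\dot M\le0$ and
\[
\tfrac32f+rd=\tfrac32-y^{-1}+O(\eta)\ge\tfrac12+O(\eta)\qquad(y\ge1).
\]
Integration over $\cC$ bounds $\|r^ju_j\|_0$ and $\|M^j\underline u_j\|_0$, which proves \eqref{eq:gain}. Summing over spherical harmonics proves the proposition.
\end{proof}

\section{The Unruh state}\label{sec:U}

\subsection{A parametrix at scale $r$}
A \emph{box} at radius $r$ is a coordinate neighbourhood of size $\delta_*r$ in $t$ and $r$, and of size $\delta_*$ on $\sph$. Here $\delta_*$ is a small constant. On a box meeting $\cD$, the metric $r^{-2}g$ ranges over a bounded set of uniformly Lorentzian metrics in the rescaled coordinates.

Let $H$ be $\Re H_j^+$, with $\log|\sigma|$ replaced by $\log(|\sigma|/rr')$, and multiplied by a symmetric cutoff. The cutoff equals $1$ near the diagonal and vanishes unless $x,x'$ lie in a common box. The change of logarithm adds to $C_{ab}$ a local term of size $r^{-4}\log r$. Two points of one slice $\Sigma_s$ at which the cutoff is not constant are uniformly spacelike separated. By (H2), we therefore have
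\begin{equation}\label{eq:PH}
(\cP\otimes1)(rr'H),\ (1\otimes\cP)(rr'H)=\Ob(r^{-2})
\end{equation}
near the diagonal and near each $\Sigma_s\times\Sigma_s$. These errors vanish unless $x,x'$ lie in a common box. For a Hadamard two-point function $W$ we write
\[
\mathsf Z=rr'(\Re W-H).
\]

We adopt two conventions. First, smoothness of $\mathsf Z$ and bounds such as \eqref{eq:PH} are understood up to an order which tends to infinity with $j$. This suffices, because each estimate below involves finitely many derivatives, while $W$ and $T$ do not depend on $j$.

Second, we call a quantity \emph{local} if it is obtained from the metric on boundedly many adjacent boxes by the Hadamard construction and by solving Cauchy problems in those boxes. After rescaling to unit size, a local quantity depends smoothly on the metric, with a finite loss of derivatives. Hence its $\Ob$ bounds are inherited by its derivatives along any family of metrics whose parameter derivatives are $\Ob(1)$. The bound on its first derivative is linear in the size of the variation on those boxes.

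\subsection{Definition of the state}

\begin{definition}\label{def:Unruh}
Let $s_i\to-\infty$, and let $W_i$ be Hadamard two-point functions defined to the future of $\Sigma_{s_i}$. The sequence is \emph{regular} if the Cauchy data of $\mathsf Z_i$ on $\Sigma_{s_i}\times\Sigma_{s_i}$ are $\Ob(1)$, uniformly in $i$. The \emph{Unruh state} of $g$ is the common limit of all regular sequences.
\end{definition}

Regularity says that on the initial slice there is no excitation at radius $r$ with wavelength much shorter than $r$. This is our form of the condition of no incoming radiation. The next lemma shows that it is satisfied by in-vacua of collapse geometries. Its proof is a uniform version of the deformation argument of \cite{FNW}.

\begin{lemma}
Regular sequences exist.
\end{lemma}

\begin{proof}
Fix $s\ll t_0$. Put $\rho=(r^2+M(s)^2)^{1/2}$ and $\tilde s=(\tau-s)/\rho$, and regard $(r,\omega)$ as polar coordinates on $\rr^3$. On the slab $|\tilde s|<3\delta_*$, interpolate lapse, shift and spatial metric relative to $\tilde s$ between those of $g$ and those of $-d\tau^2+dr^2+r^2g_{\sph}$. Do this so that the resulting metric $g'$ equals $g$ where $\tilde s\ge-\delta_*$ and $r\ge\frac34M(s)$, and is flat where $\tilde s\le-2\delta_*$ or $r\le\frac23M(s)$. Then $\rho^{-2}g'$ has bounded geometry uniformly in $s$, and the level sets of $\tilde s$ are uniformly spacelike Cauchy surfaces.

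Let $W'$ be the state of $g'$ which equals the Minkowski vacuum for $\tilde s<-2\delta_*$. On a level set in that region, the data of $\rho\rho'(\Re W'-H)$ vanish near the diagonal. Elsewhere they are bounded with all derivatives at scale $\rho$, because the vacuum kernel at distance $D$ is of size $D^{-2}$ and $D^2\gtrsim\rho\rho'$. By \eqref{eq:PH} for $g'$, these data obey a linear hyperbolic evolution equation in $\tilde s$ with uniformly bounded coefficients and source. They therefore remain bounded up to $\tilde s=0$. Now evolve the Cauchy data of $W'$ from $\Sigma_s$ with the metric $g$.
\end{proof}

Let $E^+$ be the retarded inverse of $\cP$. For a kernel $S$, let $\|S\|_{k,\vartheta}$ be its norm as a bilinear form on the dual of the Hilbert space with norm $\|r^2\cdot\|_{k,\vartheta}$. Write $M_1=M(t_1)$.

\begin{lemma}\label{lem:kernel}
Let $\cC$ be a cone as in Proposition~\ref{prop:cl}.
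\begin{enumerate}
\item Suppose $S$ is supported within boundedly many boxes of the diagonal and $S=\Ob(hr^{-4})$, where $h$ varies by a bounded factor on each box. Then $\|S\|_{k,\vartheta}\lesssim M_1^{-1/2}\sup_\cC(h\varpi^\vartheta)$.
\item Suppose $S=\Ob(r^{-2}r'^{-2})$ is supported in the square of a slab $\{s\le\tau\le s+\delta_*r\}$. Then $\|S\|_{k,\vartheta}\lesssim M_1^{-1/2}\sup_{\rm slab}\varpi^\vartheta$.
\item Let $x,x'\in\cC$ lie in the region $t\ge t_1-\varrho$, $r\gtrsim\varrho$. Then for each $\alpha,\alpha'$ and some $k$,
\[
\bigl|(D^\alpha\otimes D^{\alpha'})(E^+\otimes E^+)S(x,x')\bigr|\lesssim M_1^{-1}\varrho^{3/2}\|S\|_{k,\vartheta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A function $F=\Ob(r^{-2})$ supported in one box satisfies
\[
\|r^2F\|^2_{k,\vartheta}\lesssim\varpi^\vartheta r^{-1/2}\lesssim\varpi^\vartheta M_1^{-1/2}.
\]
Localize $S$ to products of two boxes, using a partition of unity with bounded overlap. Expand each piece in a rapidly convergent Fourier series of products $F\otimes F'$.

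In case (1), each box is paired with boundedly many others, and functions supported in disjoint boxes are orthogonal. So the norm of $S$ is bounded by a constant times the supremum of the norms of the pieces. In case (2), the slab contains boundedly many boxes for each dyadic range of $r$, and $\sum r^{-1/4}\lesssim M_1^{-1/4}$ over these ranges.

For (3), apply the Sobolev inequality on a set of size $M_1\times\varrho$ in $(t,r)$. This gives $|D^\alpha\psi(x)|^2\lesssim M_1^{-1}\varrho^{3/2}\|\psi\|^2_{k,\vartheta}$ for some $k$. Then use Proposition~\ref{prop:cl} in each variable.
\end{proof}

\begin{proposition}\label{prop:rep}
All regular sequences converge to the same spherically symmetric Hadamard two-point function $W$. Near the diagonal,
\begin{equation}\label{eq:rep}
\mathsf Z=\mathsf Z_\loc+(E^+\otimes E^+)S,\qquad \mathsf Z_\loc=\Ob(1),\quad S=\Ob(r^{-4}),
\end{equation}
where $\mathsf Z_\loc$ and $S$ are local, and $S$ is supported within boundedly many boxes of the diagonal.
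\end{proposition}

\begin{proof}
Let $\mathsf Z_i^s$ be the solution of $\cP$ in both variables which has the same Cauchy data as $\mathsf Z_i$ on $\Sigma_s\times\Sigma_s$. Then $\Xi^s=\partial_s\mathsf Z_i^s$ is a bisolution. Its Cauchy data on $\Sigma_s\times\Sigma_s$ are built from the errors \eqref{eq:PH}. They are thus independent of $i$, local, supported near the diagonal, and $\Ob(r^{-1})$. We have
\begin{equation}\label{eq:Duh}
\mathsf Z_i^s=\mathsf Z_i^{s_i}+\int_{s_i}^s\Xi^{s'}ds' .
\end{equation}

Let $\chi_s=\chi((\tau-s)/\delta_*r)$, where $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For a solution $\psi$ we have $\chi_s\psi=E^+[\cP,\chi_s]\psi$. Accordingly, set
\[
S^s=([\cP,\chi_s]\otimes[\cP,\chi_s])\,\Xi^s,\qquad S_i^0=([\cP,\chi_{s_i}]\otimes[\cP,\chi_{s_i}])\,\mathsf Z_i^{s_i},\qquad S=\int S^s ds .
\]
Only an $s$-interval of length $O(r)$ contributes to $S$ at a given point. So $S$ is local and $\Ob(r^{-4})$, and the kernels $S_i^0$ satisfy the hypothesis of Lemma~\ref{lem:kernel}(2).

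Fix a cone and take $\vartheta=\theta$. By Lemma~\ref{lem:kernel}(1),(2), the norms of $S_i^0$ and of $\int_{-\infty}^{s_i}S^sds$ tend to zero as $i\to\infty$. On a given compact set, and for large $i,i'$, equation \eqref{eq:Duh} gives
\[
rr'(W_i-W_{i'})=(E^+\otimes E^+)\Bigl(S_i^0-S_{i'}^0+\int_{s_i}^{s_{i'}}S^sds\Bigr).
\]
By Proposition~\ref{prop:cl}, this tends to zero in $C^\infty$. Hence $W_i$ converges to a Hadamard two-point function $W$; positivity passes to the limit. Interlacing two regular sequences shows that the limit is unique. It is therefore rotation invariant.

Given a small box, choose $s$ so that $\Sigma_s$ passes just below it. Passing to the limit in \eqref{eq:Duh}, we find \eqref{eq:rep} on this box with
\[
\mathsf Z_\loc=\mathsf Z-\mathsf Z^s+\int\bigl(\mathbf 1_{\{s'\le s\}}-\chi_{s'}\otimes\chi_{s'}\bigr)\Xi^{s'}ds' .
\]
The difference $\mathsf Z-\mathsf Z^s$ has zero Cauchy data and solves equations whose sources are the errors \eqref{eq:PH}. The integrand vanishes unless $|s'-s|\lesssim\delta_*r$. So $\mathsf Z_\loc$ is local and $\Ob(1)$.
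\end{proof}

\begin{remark}\label{rem:causal}
The limit does not depend on $j$, on the cutoffs, or on the size of the boxes. By the same proof, the Unruh state is covariant under time translations of the metric. Its restriction to the interior of a past set such as $\{M\le r\le AM^3\}$ depends only on the metric on that set. To see this, pass to a slightly smaller past set and take the boxes small. The difference of two regular sequences then has $\Ob(1)$ Cauchy data there, and so it tends to zero.
\end{remark}

\subsection{Estimates for the stress-energy tensor}
From now on $T$ denotes the stress-energy tensor of the Unruh state.

\begin{proposition}\label{prop:T}
For every admissible metric we have on $\cD$
\begin{equation}\label{eq:T}
T=\Os\bigl(M^{-4}\log|t|\bigr),\qquad T^t{}_t,\ r^{-1}B[T]=\Os\bigl(M^{-4}y^{-5/2}\log|t|\bigr).
\end{equation}
Next, let $g_\lambda$ be a smooth family of uniformly admissible metrics, and let $(t_1,r_1)\in\cD$. Let $\cC$ be the cone with $\varrho=\max(r_1,Y_0M_1)$. Suppose that, at fixed $(t,r)$ and on the boxes near $\cC$,
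\begin{equation}\label{eq:var}
\partial_\lambda(\log M,\ \mu,\ \log N)=\Ob\bigl(\epsilon\,\varpi^{-\theta/2}\bigr).
\end{equation}
Then the values at $(t_1,r_1)$ of the $\lambda$-derivatives of the quantities in \eqref{eq:T} are bounded by $\epsilon$ times the right-hand sides in \eqref{eq:T}.
\end{proposition}

\begin{proof}
By (H3) and \eqref{eq:rep}, $T$ is the sum of a local term of size $r^{-4}\log|t|$ and of $T^{\rm cl}$ applied to $(rr')^{-1}(E^+\otimes E^+)S$. By Lemma~\ref{lem:kernel} with $\vartheta=0$,
\begin{equation}\label{eq:out}
(D^\alpha\otimes D^{\alpha'})(E^+\otimes E^+)S=O(y^{3/2})
\end{equation}
near $(t_1,r_1)$. Every derivative in $T^{\rm cl}$ costs at most $M^{-1}$, so this contribution is $O(M^{-4}y^{-1/2})$. For $y\ge4$, the classical expressions
\[
T^t{}_t=-\tfrac12\bigl(f(\partial_r\phi)^2+r^{-2}|\nabla_{\sph}\phi|^2\bigr),\qquad B[T]=\tfrac r2(\partial_r\phi)^2
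\]
contain no time derivative. Their contribution is therefore $O(r^{-4}y^{3/2})$ and $O(r^{-3}y^{3/2})$, respectively. This proves \eqref{eq:T} for the quantities themselves and for their $r\partial_r$-derivatives.

Now consider a family $g_\lambda$. The leading term $2\partial_t\partial_r$ in \eqref{eq:Pfar} does not depend on $\lambda$. Hence each $r^2\partial_\lambda^i\cP$ with $i\ge1$ is a second-order operator in the fields $D$. Its coefficients are controlled by the $\lambda$-derivatives of $(\log M,\mu,\log N)$. We also have
\[
\partial_\lambda E^+=-E^+(\partial_\lambda\cP)E^+ .
\]
To justify differentiating \eqref{eq:rep}, one first restricts the integral defining $S$ to $s\ge s_i$. The bounds below are uniform in $i$.

Suppose first that all $\lambda$-derivatives of $(\log M,\mu,\log N)$ are $\Ob(1)$. Then $\partial_\lambda^i((E^+\otimes E^+)S)$ is a finite sum of terms in which products of $E^+$ and $\partial_\lambda^{i'}\cP$ act on $\partial_\lambda^{i''}S$. By Proposition~\ref{prop:cl} and Lemma~\ref{lem:kernel}, each of them satisfies \eqref{eq:out}. We apply this to the family obtained by replacing $t$ with $t+\lambda|t_1|$ in $M,\mu,n$. It satisfies the assumption, because the metric varies slowly and $|t|\gtrsim|t_1|$ near $\cC$. For this family $\partial_\lambda T=|t_1|\partial_tT$, and \eqref{eq:T} follows.

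Finally, assume \eqref{eq:var}. Then
\[
\|r^2(\partial_\lambda\cP)\psi\|_{k,\theta}\lesssim\epsilon\|\psi\|_{k+2,0},\qquad \|\partial_\lambda S\|_{k,\theta}\lesssim\epsilon M_1^{-1/2}.
\]
In each term of $\partial_\lambda((E^+\otimes E^+)S)$, use Proposition~\ref{prop:cl} with $\vartheta=\theta$ for the factors $E^+$ acting after the differentiated one. Use it with $\vartheta=0$ for the other factors. This gives \eqref{eq:out} with an extra factor $\epsilon$. The local term gains the same factor, since $\varpi\asymp1$ near $(t_1,r_1)$.
\end{proof}

\section{The flux on the Schwarzschild spacetime}\label{sec:flux}

We now compute the flux of the state of Definition~\ref{def:Unruh} when the mass is constant. The argument at the horizon follows the idea of Damour and Ruffini \cite{DaRu}, with the Hadamard condition in place of their analyticity prescription; compare \cite{KW,FH}.

\begin{proposition}\label{prop:flux}
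On the Schwarzschild spacetime of mass $M$, we have $4\pi r^2T^r{}_t=-c/M^2$ for $r>2M$.
\end{proposition}

\begin{proof}
We take $M=1$, so that the surface gravity is $\kappa=1/4$. For general $M$ the argument is the same, and the final integral scales as $M^{-2}$. By Remark~\ref{rem:causal}, $W$ is stationary. It therefore extends to all $t\in\rr$ and $r>1$. Fix $\ell$, and let $w$ be the corresponding component of $rr'W$.

\emph{Step 1: modes.} For $\omega\ne0$, let $\psi_\up$ and $\psi_\inn$ be the solutions of $-\psi''+\cW\psi=\omega^2\psi$ with unit incoming amplitude at $x=-\infty$ and $x=+\infty$, respectively, and no incoming part at the other end. Then $\Im(\bar\psi_\up\psi_\up')=\omega\Gamma_\ell(\omega)$. In the exterior, the spectral theorem shows that the $\ell$-component of $rr'\,iE$ is
\begin{equation}\label{eq:comm}
\int_\rr e^{-i\omega(t_s-t_s')}\bigl(\psi_\up\otimes\bar\psi_\up+\psi_\inn\otimes\bar\psi_\inn\bigr)\frac{d\omega}{4\pi\omega}.
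\end{equation}

In the coordinates $(t,r)$, the radial equation has a regular singular point at $\rho=r-2=0$, with exponents $0$ and $i\omega/\kappa$. It has no solution supported at $\rho=0$. It also has no solution consisting of a nonzero jump of the smooth solution plus terms supported at $\rho=0$. So its space of distributional solutions on $r>1$ has dimension three. We use the following basis.
\begin{itemize}
\item $e_\inn$ is the smooth continuation of $\psi_\inn$ across the horizon.
\item $e_\pm$ are the continuations of $\psi_\up$ in which the singular factor $\rho^{i\omega/\kappa}$ is replaced by $(\rho\pm i0)^{i\omega/\kappa}$.
\end{itemize}
Since $w$ is stationary and of positive type, the Bochner--Schwartz theorem gives
\[
w=w_0+\int_{\omega\ne0}e^{-i\omega(t-t')}\sum_{i,j}C_{ij}(\omega)\,e_i\otimes\bar e_j\,d\mathfrak m(\omega).
\]
Here $w_0$ is independent of time, $\mathfrak m$ is a positive measure, and $C(\omega)\ge0$. For a test function $h$, put $h_i(\omega)=\int he^{-i\omega t}e_i\,dt\,dr$. Then
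\begin{equation}\label{eq:pos}
\int\sum_{i,j}C_{ij}h_i\bar h_j\,d\mathfrak m\le w(h,\bar h).
\end{equation}

\emph{Step 2: the horizon.} Let $h=a(t)b(\rho)e^{i\lambda\rho}$, with $b$ supported near $0$ and $b(0)=1$. The vector $g^{-1}dr$ is future directed on the horizon. The Hadamard condition therefore gives $w(h,\bar h)=O(\lambda^{-\infty})$ as $\lambda\to+\infty$. For fixed $\omega$, both $h_\inn$ and $h_+$ are $O(\lambda^{-\infty})$. On the other hand, $\lambda|h_-|$ converges to a positive multiple of $|\hat a(\omega)|$. By \eqref{eq:pos} and Fatou's lemma, $C_{--}=0$ almost everywhere. The corresponding row and column of $C$ vanish as well.

\emph{Step 3: infinity.} Let $v=t_s+x$. Take $h=e^{i\omega_0v}a(v/R)b(r/R)$, with $\omega_0$ in a compact interval $I\subset(-\infty,0)$. Here $a$ and $b$ are bump functions with small supports near $0$ and $1$. By stationarity, we may assume that $h$ is supported in a box in $\cD$.

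We claim that $w(h,\bar h)=O(R^{-\infty})$, uniformly in $\omega_0$. By \eqref{eq:rep} and (H2), on this box $rr'W$ is the sum of three terms: the rescaled parametrix $rr'H_j^+$, a term which is $\Ob(\log R)$, and $(E^+\otimes E^+)S$. After rescaling to unit size, $h$ oscillates with frequency $\sim R$. For the first term, the relevant covector is $-\omega_0\,dv$. It is past directed, so it lies outside the wavefront set, uniformly over the bounded family of rescaled metrics. For the second term, we integrate by parts. For the third, we integrate by parts with $rL$, using $Lv=2$ and \eqref{eq:out}. This proves the claim.

Now fix $\omega$ in the interior of $I$. The asymptotics of the modes at $x=+\infty$ and the Riemann--Lebesgue lemma show that $R^{-3}\int_I|h_\inn(\omega)|^2d\omega_0$ has a positive limit, while $R^{-3}\int_I|h_+(\omega)|^2d\omega_0\to0$. We integrate \eqref{eq:pos} over $\omega_0$ and use Fatou's lemma. This gives $C_{\inn,\inn}=0$ for almost all $\omega<0$.

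\emph{Step 4: the commutator.} For $\omega<0$, only $C_{++}$ remains. Let $\mathfrak m'$ be the reflection of $C_{++}\mathfrak m|_{\omega<0}$ to $\omega>0$. Since $\bar e_+(-\omega)=e_-(\omega)$, the part of $w-\bar w$ with frequency $\omega>0$ is
\[
\sum_{i,j\in\{\inn,+\}}C_{ij}\,e_i\otimes\bar e_j\,d\mathfrak m-e_-\otimes\bar e_-\,d\mathfrak m'.
\]
Comparison with \eqref{eq:comm} in the exterior gives, for $\omega>0$,
\[
C_{\inn,+}=0,\qquad C_{\inn,\inn}\,d\mathfrak m=C_{++}\,d\mathfrak m-d\mathfrak m'=\frac{d\omega}{4\pi\omega}.
\]

Next, let the first point lie in the interior and the second in the exterior. Then the commutator function is minus the retarded Green function. By Proposition~\ref{prop:cl} with $\vartheta=0$, the retarded solution for a test function lies in $L^2(\rr_t;H^k([1,2]))$ for every $k$. Its Fourier transform in time thus contains no term $|\rho|^{i\omega/\kappa}$. For $\rho<0$ we have $(\rho\pm i0)^{i\omega/\kappa}=e^{\mp\pi\omega/\kappa}|\rho|^{i\omega/\kappa}$. We conclude that $e^{-\pi\omega/\kappa}C_{++}\,d\mathfrak m=e^{\pi\omega/\kappa}d\mathfrak m'$, and hence
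\[
d\mathfrak m'=\frac1{e^{8\pi\omega}-1}\,\frac{d\omega}{4\pi\omega}.
\]
For $\omega\ne0$, this is the mode sum of \cite{Unr}.

\emph{Step 5: the flux.} Let $\iota$ be the isometry $t_s\mapsto-t_s$ of the exterior. Then $\iota^*\bar W$ is a Hadamard two-point function with the opposite flux. By (H1) and (H3), the kernel $D=\Re W-\iota^*\Re W$ is smooth, and $2T^r{}_t=\partial_x\partial_{t'}D$ on the diagonal. The term $w_0$ does not contribute to $D$. Nor does the vacuum part of the mode sum, because $\psi_\up\otimes\bar\psi_\up+\psi_\inn\otimes\bar\psi_\inn$ is real. So the $\ell$-component of $rr'D$ is
\[
\int_0^\infty\frac{\sin\bigl(\omega(t_s-t_s')\bigr)}{e^{8\pi\omega}-1}\,\Im\bigl(\psi_\up(x)\bar\psi_\up(x')\bigr)\,\frac{d\omega}{\pi\omega}.
\]
This integral converges locally with all derivatives. At large $\omega$, this is due to the Planck factor. At small $\omega$, positivity of $w$ gives absolute convergence after smearing in $r$, and the radial equation converts this into local $C^k$ bounds.

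Applying $\partial_x\partial_{t'}$ on the diagonal yields $-\pi^{-1}\int_0^\infty\omega\Gamma_\ell\,(e^{8\pi\omega}-1)^{-1}d\omega$. The expansion of the smooth kernel $D$ in spherical harmonics converges absolutely. Summing it gives $4\pi r^2T^r{}_t=-c$, with $c$ finite. Finally $c>0$, because $\Gamma_\ell(\omega)>0$ for $\omega\neq0$.
\end{proof}

The quasi-stationary approximation can now be justified for every admissible metric.

\begin{corollary}\label{cor:frozen}
Let $g$ be admissible and $\delta_1<\min(\theta/3,\delta_0)$. Then at $y=4$,
\[
4\pi r^2T^r{}_t=-cM^{-2}\bigl(1+O(|t|^{-\delta_1})\bigr).
\]
\end{corollary}

\begin{proof}
Fix $t_1$. On $t\le t_1/2$, consider the family
\[
M_\lambda=M^\lambda M_1^{1-\lambda},\qquad \mu_\lambda=\lambda\mu,\qquad n_\lambda=\lambda n,\qquad \lambda\in[0,1],
\]
where $\mu$ and $n$ are regarded as functions of $(t,y)$. It is uniformly admissible, and it joins the Schwarzschild metric of mass $M_1$ to $g$. With $\varrho=Y_0M_1$, we have near $\cC$
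\[
\log\frac M{M_1}=\Ob\Bigl(\Bigl(\frac{\varrho+|t-t_1|}{|t_1|}\Bigr)^{\theta/2}\Bigr).
\]
So \eqref{eq:var} holds with $\epsilon=(M_1/|t_1|)^{\theta/2}+|t_1|^{-\delta_0}$. Now apply Propositions~\ref{prop:T} and~\ref{prop:flux}.
\end{proof}

\section{The semiclassical Einstein equation}\label{sec:SCE}

\subsection{The fixed point problem}
We use $M$ as the time coordinate. The unknown is a triple $X=(\varphi,\mu,n)$. Here $\varphi=\varphi(M)$, while $\mu$ and $n$ are functions of $(M,y)$, defined for large $M$ and $1\le y\le AM^2$, with $\mu(M,4)=0$. Bounds of type $\Os$ now refer to $M\partial_M$ and $y\partial_y$. We write $\Os(M^{-a+0})$ for a bound that holds with every exponent larger than $-a$. We call $X$ \emph{small} if its components are $\Os(M^{-\delta'})$ for some $\delta'>0$.

A small triple defines an admissible metric in two steps. First, extend $\mu$ and $n$ in the variable $\log y$ by a fixed linear extension operator \cite{See}, followed by a cutoff. Second, define $M(t)$ by
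\begin{equation}\label{eq:Mdot}
\dot M=-cM^{-2}(1+\varphi(M)).
\end{equation}
Then $3c|t|\sim M^3$, and the two meanings of $\Os$ agree. For large $M$, the region $1\le y\le AM^2$ is a past set contained in $\cD$. By Remark~\ref{rem:causal}, the tensor $T$ on this region depends neither on the extension nor on the origin of $t$.

Guided by \eqref{eq:Ein}, we define $\Theta(X)=(\varphi^\sharp,\mu^\sharp,n^\sharp)$ by
\begin{equation}\label{eq:Theta}
\begin{gathered}
\mu^\sharp=-4\pi M^2\int_4^yy'^2\,T^t{}_t\,dy',\qquad n^\sharp=My^2\bigl(8\pi B[T]+\Upsilon\bigr),\\
-cM^{-2}(1+\varphi^\sharp)=\frac{4\pi r^2T^r{}_t}{1+16\pi r^2T^t{}_t}\bigg|_{y=4}.
\end{gathered}
\end{equation}
The last formula comes from $M(t)=m(t,4M(t))$, which gives
\begin{equation}\label{eq:chain}
\dot M\,(1-4\partial_rm)=\partial_tm\qquad\text{at }y=4 .
\end{equation}

\begin{lemma}\label{lem:Theta}
If $X$ is small, then so is $\Theta(X)$, and
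\begin{equation}\label{eq:mun}
\mu^\sharp,\ n^\sharp=\Os\bigl(M^{-2}y^{1/2}\log M\bigr)=\Os\bigl(M^{-1}\log M\bigr).
\end{equation}
Moreover, $G-8\pi T=O(M^{-\infty})$ if and only if $X-\Theta(X)=O(M^{-\infty})$. In that case, both bounds hold with all derivatives.
\end{lemma}

\begin{proof}
The bound \eqref{eq:mun} follows from \eqref{eq:T}, from $\Upsilon=\Os(M^{-3})$, and from $y\le AM^2$. By Corollary~\ref{cor:frozen}, $\varphi^\sharp$ decays at a polynomial rate. By \eqref{eq:T}, it is $\Os(\log M)$. Interpolation shows that it is small.

Put $\cE=G-8\pi T$. This tensor is conserved and spherically symmetric. By \eqref{eq:Ein} and \eqref{eq:chain}, the condition $X-\Theta(X)=O(M^{-\infty})$ is equivalent to the condition that $\cE^t{}_t$, $B[\cE]$ and $\cE^r{}_t|_{y=4}$ are $O(M^{-\infty})$. Lemma~\ref{lem:Bianchi} completes the proof.
\end{proof}

For $a\ge0$, let $\cF^a$ be the space of triples with
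\[
\varphi=\Os(M^{-a+0}),\qquad \mu,\ n=\Os(M^{-a-\theta+0}).
\]

\begin{lemma}\label{lem:contr}
If $X$ and $X'$ are small and $X-X'\in\cF^a$, then $\Theta(X)-\Theta(X')\in\cF^{a+\theta}$.
\end{lemma}

\begin{proof}
Fix a large $M_1$, and consider $X_\lambda=X+\lambda(X'-X)$ for $\lambda\in[0,1]$. Choose the solutions of \eqref{eq:Mdot} so that $M_\lambda(t_1)=M_1$, with $t_1=-M_1^3/3c$ for all $\lambda$. The resulting metrics are uniformly admissible. Differentiating the relation $t-t_1=\int_{M_1}^{M}dM'/\dot M_\lambda$ at fixed $t$ gives
\[
\partial_\lambda\log M=\frac{\dot M}M\int_{t_1}^t\frac{\varphi'-\varphi}{1+\varphi_\lambda}\,dt' ,
\]
where $\varphi'$ is the first component of $X'$. Hence, near any cone with top $t=t_1$,
\begin{equation}\label{eq:varX}
\partial_\lambda(\log M,\mu,\log N)=\Ob\Bigl(M_1^{-a+0}\Bigl[\min\Bigl(1,\frac{\varrho+|t-t_1|}{|t_1|}\Bigr)+M_1^{-\theta}\Bigr]\Bigr).
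\end{equation}
In particular, \eqref{eq:var} always holds with $\epsilon=M_1^{-a+0}$. By Proposition~\ref{prop:T}, the differences of $T^t{}_t$ and of $r^{-1}B[T]$ for the two metrics are $O(M^{-4-a+0}y^{-5/2})$ at fixed $(M,y)$. The difference of the explicit terms $\Upsilon$ is $O(M^{-3-a+0})$. By \eqref{eq:Theta}, the differences of $\mu^\sharp$ and of $n^\sharp$ are therefore $O(M^{-a-1+0})$. This is sufficient, since $2\theta\le1$.

For $\varphi^\sharp$, we evaluate $T$ at $y=4$, where $\varrho=Y_0M_1$. Since $|t_1|\asymp M_1^3$,
\[
\min\Bigl(1,\frac{\varrho+|t-t_1|}{|t_1|}\Bigr)\le\Bigl(\frac\varrho{|t_1|}\Bigr)^{\theta/2}\varpi^{-\theta/2}\lesssim M_1^{-\theta}\,\varpi^{-\theta/2}.
\]
So \eqref{eq:var} now holds with $\epsilon=M_1^{-a-\theta+0}$. The difference of $\varphi^\sharp$ is therefore $O(M^{-a-\theta+0})$.

These are bounds on the values only. By \eqref{eq:T}, the differences of $\varphi^\sharp$ and of $M\mu^\sharp$, $Mn^\sharp$ are also $\Os(\log M)$. Interpolation on unit squares in $(\log M,\log y)$ extends the bounds to all derivatives, with an arbitrarily small loss in the exponent.
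\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\emph{Existence.} Let $X_0=0$ and $X_{i+1}=\Theta(X_i)$. By Lemma~\ref{lem:Theta}, all $X_i$ are small and $X_1-X_0\in\cF^0$. By Lemma~\ref{lem:contr}, $X_{i+1}-X_i\in\cF^{i\theta}$ for every $i$.

We form the asymptotic sum
\[
X=\sum_{i\ge0}\chi(M/R_i)\,(X_{i+1}-X_i),
\]
where $\chi$ vanishes near $0$ and equals $1$ near $\infty$, and $R_i\to\infty$ sufficiently fast. Then $X$ is small, and $X-X_i\in\cF^{i\theta}$ for every $i$. By Lemma~\ref{lem:contr},
\[
\Theta(X)-X=\bigl(\Theta(X)-\Theta(X_i)\bigr)+(X_{i+1}-X)\in\cF^{(i+1)\theta}
\]
for every $i$. Let $g$ be the metric defined by $X$, restricted to $M>M_0$ for a large $M_0$, and take its Unruh state. This state is Hadamard by Proposition~\ref{prop:rep}. Lemma~\ref{lem:Theta} gives statement (1). Statement (2) follows from \eqref{eq:Mdot} and the smallness of $\varphi$.

The first claim in (3) is \eqref{eq:mun}. The apparent horizon $f=0$ lies at $r_H=2M(1+\Os(M^{-2}\log M))$. So $\dot r_H=2\dot M(1+o(1))<0$. Its tangent $\partial_t+\dot r_H\partial_r$ has squared norm $2N\dot r_H<0$, and is therefore timelike. Finally, by \eqref{eq:Ein} and \eqref{eq:mun},
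\[
4\pi r^2T^r{}_t=\partial_tm+O(M^{-\infty})=\dot M\bigl(1+O(M^{-1}\log M)\bigr)
\]
at every radius. This proves (3).

\smallskip\noindent
\emph{Uniqueness.} Let $g'$ be an admissible metric whose Unruh state solves \eqref{eq:SCE} on $\cD$ up to $O(|t|^{-\infty})$. Denote its mass by $M$. Admissibility gives $\partial_rm=O(|t|^{-\delta_0})$ at $y=4$. From \eqref{eq:Ein}, \eqref{eq:chain} and Corollary~\ref{cor:frozen} we obtain
\[
M^2\dot M=-c+O(|t|^{-\delta_1}).
\]
Hence $M^3\sim3c|t|$, and $M$ can be used as the time coordinate. Since $M^2\dot M=\Os(1)$, interpolation shows that $g'$ is described by a small triple $X'$.

By Lemma~\ref{lem:Theta}, $X'-\Theta(X')=\Os(M^{-\infty})$. Together with \eqref{eq:mun}, this gives $X-X'\in\cF^0$. If $X-X'\in\cF^a$, then Lemma~\ref{lem:contr} gives
\[
X-X'=\Theta(X)-\Theta(X')+\Os(M^{-\infty})\in\cF^{a+\theta}.
\]
By induction, $X-X'=\Os(M^{-\infty})$. Thus $g'$ agrees with $g$ to all orders, and its mass obeys (2). \qed

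\appendix
\section{List of notations}
\begin{itemize}
\item $M(t)$, $y=r/M$: mass at $r=4M$, and rescaled radius.
\item $m$, $f$, $N$, $\nu$, $\beta$: metric functions in \eqref{eq:g}.
\item $X=(\varphi,\mu,n)$: deviations from Hawking's law and from Schwarzschild.
\item $L$, $\Lb$, $d$, $\db$: radial null frame and its divergences.
\item $\tau$, $\Sigma_s$: spacelike time function and its level sets.
\item $\Os$, $\Ob$: bounds with derivatives along $t\partial_t,r\partial_r$, and along $r\partial_t,r\partial_r,\Omega$.
\item $\cC$, $\varpi$, $\|\cdot\|_{k,\vartheta}$: cone, time weight and norms of Section~\ref{sec:cl}.
\item $\cP$, $E^+$: wave operator acting on $\psi=r\phi$, and its retarded inverse.
\item $H$, $\mathsf Z$, $S$: parametrix at scale $r$, smooth remainder, and its local source.
\item $B$, $\Upsilon$: the terms in the equation for $N$ in \eqref{eq:Ein}.
\end{itemize}

\end{document}
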